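\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\allowdisplaybreaks

\begin{document}
\title[Large gaps without the Riemann Hypothesis]{On large gaps between zeros of the Riemann zeta-function without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that infinitely many gaps between consecutive ordinates of the non-trivial zeros of the Riemann zeta-function are longer than $3/2$ times the average spacing. All zeros are counted, whether or not they lie on the critical line. The best unconditional constant known before was $1+2.36\cdot10^{-6}$.
\end{abstract}
\maketitle

\section{Introduction}
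Write $\rho=\beta+i\gamma$ for the non-trivial zeros of the Riemann zeta-function $\zeta(s)$, and let $\gamma'$ be the ordinate that follows $\gamma$. There are asymptotically $\frac T{2\pi}\log T$ ordinates in $(0,T]$, so the largest gaps are measured against the average by
\[
\lambda=\limsup_{\gamma\to\infty}\,(\gamma'-\gamma)\frac{\log\gamma}{2\pi}.
\]
Trivially $\lambda\ge1$, and Montgomery \cite{Mo} conjectured that $\lambda=\infty$. Feng and Wu \cite{FW} proved $\lambda>3.072$ on the Generalized Riemann Hypothesis (GRH). Here we ask how much of such a bound survives when nothing is assumed about the zeros.

\begin{theorem}\label{t1}
Unconditionally, $\lambda>3/2$.
\end{theorem}

Selberg \cite{Se2} announced that $\lambda>1$ unconditionally, and Heath-Brown gave a proof in \cite[\S9.26]{Ti}. Simoni\v c, Trudgian and Turnage-Butterbaugh \cite{STT} made this explicit with $\lambda>1+10^{-10^{13}}$. Recently Zhao \cite{Zh}, building on Tsang \cite{Ts}, reached $\lambda\ge1+2.36\cdot10^{-6}$. These results hold for a positive proportion of the gaps, which we do not claim for ours.

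Much more is known conditionally. On the Riemann Hypothesis (RH), Mueller \cite{Mu} obtained $1.9$, Montgomery and Odlyzko \cite{MO} $1.9799$, and Conrey, Ghosh and Gonek \cite{CGG1} $2.337$. The papers \cite{CGG2,Ng,Bu,FW} assume GRH. Hall \cite{Ha} obtained $2.63$, and Bui and Milinovich \cite{BM} $3.18$, for gaps between zeros \emph{on the critical line}. Such a gap may contain ordinates of other zeros, so these two theorems give no unconditional bound for $\lambda$. The record on RH is $\lambda>3.638$, due to Durkan and Pearce-Crump \cite{DP}. Thus Theorem \ref{t1} improves on \cite{FW} in the hypothesis, at the cost of a smaller constant. We have not been able to reach $3.072$ unconditionally.

We start from Mueller's idea of comparing the mean of a non-negative weight with its mean near the zeros. Put $L=\log T$ and $w(t)=w_0(t/T)$, where $w_0\not\equiv0$ is fixed, smooth, supported in $[\frac12,1]$, and $0\le w_0\le1$. Write
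\[
\langle\Phi\rangle=\frac{\zeta(2)}{L^4\int w}\int w(t)\Phi(t)\,dt,\qquad
x_\rho=(\gamma-t)L,\qquad y_\rho=(\beta-\tfrac12)L.
\]
For $c>0$ let
\[
\kappa(x)=c^{-1}\operatorname{meas}\{v:\ |v|\le c/2,\ |x-v|\le c\}.
\]
This trapezoid equals $1$ for $|x|\le c/2$, vanishes for $|x|\ge3c/2$, and has integral $2c$. Given an entire function $R$ that is real on the real axis, define
\begin{align*}
\M_1&=\langle R(t)^2\rangle,\\
\M_2&=\Big\langle\sum_\rho\kappa(x_\rho)R(t-iy_\rho/L)^2\Big\rangle,\\
\M_3&=\Big\langle\sum_{\beta>1/2}\kappa(x_\rho)\,|R(t+iy_\rho/L)-R(t)|^2\Big\rangle.
\end{align*}

Suppose that every closed interval of length $2c/L$ in $[T/4,2T]$ contains an ordinate. Each ordinate belongs to a zero with $\beta\ge\frac12$, so $\sum_{\beta\ge1/2}\kappa(x_\rho)\ge1$ on the support of $w$. A pair $\rho,1-\bar\rho$ off the line contributes $2\kappa(x_\rho)\Re R(t+iy_\rho/L)^2$ to the sum in $\M_2$. For real $R$ and complex $E$,
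\[
R^2-2\Re\,(R+E)^2=2|E|^2-(R+2\Re E)^2\le2|E|^2.
\]
It follows that $\M_1\le\M_2+2\M_3$. Therefore, if
\begin{equation}\label{crit}
\M_2+2\M_3<\M_1
\end{equation}
for all large $T$, then $\lambda\ge c/\pi$.

Put $[n]=(\log n)/L$. For a real smooth function $f(a,b)$ of compact support we define
\begin{equation}\label{Rf}
R_f(t)=\sum_{m,n\ge1}\frac{g([m],[n])}{\sqrt{mn}}\Big(\frac mn\Big)^{-it},\qquad g=-(\partial_a+\partial_b)f.
\end{equation}
We take $R=R_f$ with $f$ symmetric, so that $R$ is real on the real axis. Polynomials indexed by fractions $m/n$ were used for large gaps in \cite{DP}.

On RH the term $\M_3$ is absent, and bounding it is the new part of this paper. In \cite{Ts,Zh} the zeros off the line are controlled by unweighted density estimates. We instead prove a density estimate weighted by $|R_f|^2$. Its main ingredient is a Dirichlet polynomial $G$ for which $\zeta G$ approximates $R_f$, just as $\zeta$ times a mollifier approximates $1$ in Selberg's density theorem \cite{Se1}.

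To state the results, set
\[
\theta=\tfrac12-a-b,\qquad \tau=\frac{a-b}\theta,\qquad
D=\{(a,b):\ a,b>0,\ |a-b|<\tfrac23\theta\},
\]
and write $\|f\|$ for the $L^2$ norm. Let
\begin{align*}
\kappa^*(u)&=\frac1{2c}\int\kappa(x)e^{iux}dx,\\
W(\theta)&=\frac{9c}{16\pi}\Big(1.97+\frac{0.225}\theta+\frac{0.2813}{\theta^2}+\frac{0.0226}{\theta^3}+\frac{0.000282}{\theta^5}\Big),\\
\Psi(\theta)&=\frac{9c}{8\pi}\Big(1.786+\frac{0.0188}{\theta^2}+\frac{0.000174}{\theta^4}\Big).
\end{align*}
With $e_j=4^{-j}\binom{2j}j$, put $S_1=\iint f^2\tau^2\theta^2W(\theta)\,da\,db$ and
\[
S_j=\iint f^2\tau^{2j}\theta\,\Psi(\theta)\Big(e_j+\mathbf 1_{j\text{ odd}}\frac{12c^2\theta^2e_{j-1}}{j^2}\Big)da\,db\qquad(j\ge2).
\]

\begin{theorem}\label{t2}
Let $f\in C_c^\infty(D)$ be real and symmetric. As $T\to\infty$ we have $\M_1\to\|f\|^2$ and
\begin{equation}\label{M2}
\M_2\to\frac c\pi\Big(\|f\|^2-2\iiint f(a,b)f(a',b)\kappa^*(a-a')\,da\,da'\,db\Big).
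\end{equation}
\end{theorem}

\begin{theorem}\label{t3}
For the same $f$ and $c\ge3\pi/2$,
\begin{equation}\label{M3}
\limsup_{T\to\infty}\M_3\le S_1+\Big(\sqrt{S_2}+\tfrac95\sqrt{S_4}\Big)^2+\Big(\sqrt{S_3}+\tfrac95\sqrt{S_5}\Big)^2.
\end{equation}
\end{theorem}

We now deduce Theorem \ref{t1}. Take $c=3\pi/2$, and put
\[
a_1=1-4a,\quad b_1=1-4b,\quad M=\max(a_1,b_1),\quad r=\min(a_1,b_1)/M.
\]
Then $\theta=M(1+r)/4$ and $|\tau|=(1-r)/(1+r)$. The integral of a symmetric function over $D$ is $\frac18\int_{1/5}^1\int_0^1(\cdots)M\,dM\,dr$. On $D$ we choose
\[
f=M(4-3M)\,r(2-r).
\]
We need the elementary integrals
\begin{align*}
N_k&=\int_0^1M^{k+3}(4-3M)^2dM,\\
I(j,k)&=\int_{1/5}^1r^2(2-r)^2\Big(\frac{1-r}{1+r}\Big)^{2j}(1+r)^kdr.
\end{align*}
For $k=-3,-1,0,1,2,3$ we have $N_k=7,\frac{17}{15},\frac7{10},\frac{17}{35},\frac{61}{168},\frac27$. Also $8\|f\|^2=N_0I(0,0)=0.36694\ldots$. Upper bounds for the other $I(j,k)$ are
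\[
\begin{array}{c|cccccc}
(j,k)&(1,2)&(1,1)&(1,0)&(1,-1)&(1,-3)&\\
I(j,k)\le&0.0696&0.0476&0.0329&0.0230&0.0117&\\ \hline
(j,k)&(2,1)&(3,1)&(3,3)&(4,1)&(5,1)&(5,3)\\
I(j,k)\le&0.00802&0.00200&0.00343&0.00060&0.00020&0.00032
\end{array}
\]
Since $8\iint f^2\tau^2\theta^k=4^{-k}N_kI(1,k)$, we get $S_1\le0.0339\|f\|^2$. On $D$ we have $\theta\ge0.3M$, so $\Psi\le\frac{27}{16}(1.786+0.209M^{-2}+0.0215M^{-4})$. Hence
\[
\frac{S_j}{\|f\|^2}\le1.443\,e_jI(j,1)+\mathbf 1_{j\text{ odd}}\,12.19\,\frac{e_{j-1}}{j^2}I(j,3)\qquad(j\ge2).
\]
For $j=2,3,4,5$ this is at most $0.00435$, $0.00265$, $0.00024$, $0.00012$ respectively. So the right side of \eqref{M3} is less than $0.048\|f\|^2$.

Next, $\kappa/2c$ is a probability density, so Cauchy's inequality gives
\begin{align*}
\iint f(a,b)f(a',b)\kappa^*(a-a')\,da\,da'
&=\int\frac{\kappa(x)}{2c}\Big|\int f(a,b)e^{ix(a-1/10)}da\Big|^2dx\\
&\ge\Big(\int f(a,b)\kappa^*(a-\tfrac1{10})\,da\Big)^2.
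\end{align*}
From $\kappa^*(u)\ge1-5c^2u^2/24$ we have $\kappa^*(a-\frac1{10})\ge1-0.29(a_1-\frac35)^2$. Apply Cauchy's inequality in $b_1$ against $b_1(6-5b_1)$, whose square has integral $2$ on $[0,1]$. Twice the triple integral in \eqref{M2} is then at least
\begin{multline*}
\frac1{64}\Big(\iint f\cdot b_1(6-5b_1)\big(1-0.29(a_1-\tfrac35)^2\big)da_1db_1\Big)^2\\
\ge\frac{(1.10566-0.29\cdot0.06294)^2}{64}>0.4027\|f\|^2.
\end{multline*}
So the right side of \eqref{M2} is less than $0.896\|f\|^2$.

Now $0.896+2\cdot0.048=0.992<1$. Our $f$ lies in $L^2(D,\theta^{-3}da\,db)$, and $\|f\|$ and the right sides of \eqref{M2} and \eqref{M3} are continuous on this space and in $c$. The strict inequality therefore persists for some real symmetric $f\in C_c^\infty(D)$ and some $c>3\pi/2$. This gives \eqref{crit} and proves Theorem \ref{t1}.

After the preparations of Sections 2 and 3, we prove Theorem \ref{t2} in Section 4 and Theorem \ref{t3} in Section 5.

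\section{Some notation and definitions}
The letter $p$ denotes a prime, and $|F|_N$ is the $C^N$ norm of $F$. We use the local coordinate
\[
z=y+ix,\qquad s=\tfrac12+it+z/L,
\]
in which the zero $\rho$ sits at $z_\rho=y_\rho+ix_\rho$.

For $F\in C_c^\infty(\mathbb R^k)$ put $\widetilde F(\boldsymbol\xi)=\int F(\mathbf a)e^{\boldsymbol\xi\cdot\mathbf a}d\mathbf a$. On any fixed vertical lines we have $\widetilde F(\boldsymbol\xi)\ll|F|_N(1+|\boldsymbol\xi|)^{-N}$ and
\begin{equation}\label{inv}
F(\mathbf a)=(2\pi i)^{-k}\int\widetilde F(\boldsymbol\xi)e^{-\boldsymbol\xi\cdot\mathbf a}d\boldsymbol\xi.
\end{equation}
For example, $\widetilde g(\xi,\eta)=(\xi+\eta)\widetilde f(\xi,\eta)$ in \eqref{Rf}. To integrate a product of factors $1/X$, with $\Re X>0$, against such transforms, we write $1/X=\int_0^\infty e^{-Xv}dv$ and use \eqref{inv}.

Let $\Delta=\{(a,b,u):a,b,u>0,\ a+b+u<\frac12\}$. For real $F\in C_c^\infty(\Delta)$ put
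\[
f(a,b)=\int F(a,b,u)\,du,\qquad F_z=Fe^{-zu},
\]
and define
\begin{equation}\label{gz}
\begin{split}
g_z(a,b,u)={}&-(\partial_a+\partial_b)\,e^{-zu}\int_u^\infty F(a,b,v)\,dv\\
&-(z-\partial_b)\int_0^\infty F_z(a-v,b,u+v)\,dv\\
&+(z+\partial_a)\int_0^\infty F_z(a,b+v,u+v)\,dv.
\end{split}
\end{equation}
Equivalently, $g_z$ is given by the integral \eqref{inv} with $K\widetilde{F_z}(\xi,\eta,\nu)$ in place of $\widetilde F$. Here the lines are $\Re\xi=\Re\eta=|y|+1$ and $\Re\nu=|y|+2$, and
\begin{equation}\label{K}
K=\frac{\xi+\eta}{\nu-z}-\frac{z+\eta}{\nu-\xi}+\frac{z-\xi}{\nu+\eta}
=\frac{(z-\xi)(z+\eta)(\xi+\eta)}{(\nu-z)(\nu-\xi)(\nu+\eta)}.
\end{equation}
The factor $K$ is designed to produce a Cauchy determinant, as in the boson--fermion correspondence. Our mollifier and its error are
\begin{align*}
G_z(t)&=\sum_{m,n,d\ge1}\frac{\mu(d)g_z([m],[n],[d])}{\sqrt{mnd}}\Big(\frac{md}n\Big)^{-it},\\
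V_z(t)&=R_f(t)-\zeta(s)G_z(t).
\end{align*}
By \eqref{gz}, $G_z$ is entire in $z$. Only terms with $mnd\le T^{1/2-\epsilon}$ occur, where $\epsilon>0$ depends on the support of $F$.

Finally let $Q=27c^2/4$ and $\Omega=\{z:y>0,\ 3x^2-y^2<Q\}$. Put
\[
J(z)=\frac98\,y\Big(1-\frac{3x^2-y^2}Q\Big)\quad(z\in\Omega),\qquad J(z)=0\quad(z\notin\Omega),
\]
and for $n\ge2$,
\[
J_n(z)=n(n-1)\int_0^\infty v^{n-2}J(z-v)\,dv.
\]
On the support of $\kappa$ we have $\kappa(x)\le\frac98(1-3x^2/Q)$, by concavity. Thus $J\ge\kappa(x)(y+y^3/6c^2)$ for $y\ge0$, and so
\begin{equation}\label{Jlow}
J_n(z)\ge\kappa(x)y^n,\qquad J_2(z)\ge\kappa(x)y^2\Big(1+\frac{y^2}{12c^2}\Big)\qquad(y\ge0).
\end{equation}

\section{Some lemmas}
All the results of this section are unconditional.

\begin{lemma}[Gonek \cite{Go}]\label{gonek}
Let $q=h/k\ne1$, where $h,k\le T$ are positive integers, and let $q^*=\max(q,1/q)$. Then
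\[
\sum_\rho w(\gamma)q^{\rho-1/2}=-\frac{\Lambda(q^*)}{2\pi\sqrt{q^*}}\int w+O(L^2\sqrt{hk}),
\]
where the von Mangoldt function $\Lambda$ is $0$ at non-integers.
\end{lemma}

\begin{proof}
Gonek's theorem states that for $q,X>1$,
\begin{multline*}
\sum_{0<\gamma\le X}q^\rho=-\frac X{2\pi}\Lambda(q)+O\big(q\log(2qX)\log\log3q\big)\\
+O\big(\log q\,\min(X,q/\delta_q)\big)+O\big(\log2X\,\min(X,1/\log q)\big),
\end{multline*}
where $\delta_q$ is the distance from $q$ to the nearest prime power other than $q$. Here $\delta_q\ge1/k$ and $\log q\ge1/h$, so partial summation settles the case $q>1$. For $q<1$, use the symmetry $\rho\mapsto1-\bar\rho$ and take conjugates.
\end{proof}

\begin{lemma}[Young {\cite[Lemma 5]{Yo}}]\label{young}
Fix $0<\epsilon<1$ and a real $y\ne0$. Let $hk\le T^{1-\epsilon}$ and $|x|\le L^2$. Put $h_1=h/(h,k)$, $k_1=k/(h,k)$ and
\[
Z_{h,k}(z,z')=\zeta\Big(1+\frac{z+z'}L\Big)k_1^{-1/2-z/L}h_1^{-1/2-z'/L}.
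\]
Then
\[
\frac1{\int w}\int w(t)\Big(\frac hk\Big)^{-it}|\zeta(s)|^2dt
=Z_{h,k}(z,\bar z)+E_TZ_{h,k}(-\bar z,-z)+O\Big(\frac{T^{-\epsilon/5}}{\sqrt{h_1k_1}}\Big),
\]
where $E_T=e^{-2y}+O(1/L)$ does not depend on $h,k$.
\end{lemma}

This is a smoothed, termwise form of the formula of \cite{BCH}. To obtain it from Young's statement, translate $t$ by $x/L$, take both of his shifts equal to $y/L$, and move the line of integration in his cutoff function to real part $-1/4$.

For finite lists $\A,\A^-$ of complex numbers, let $d_{\A/\A^-}(n)$ be the Dirichlet coefficients of
\[
\prod_{\alpha\in\A}\zeta(s+\alpha/L)\prod_{\alpha\in\A^-}\zeta(s+\alpha/L)^{-1}.
\]
We omit $\A^-$ when it is empty. Put $Y(\A,\B)=\prod_{\alpha\in\A,\,\alpha'\in\B}\zeta(1+(\alpha+\alpha')/L)$.

\begin{lemma}\label{euler}
Suppose that $|\A|-|\A^-|=|\B|-|\B^-|=2$ and that all the shifts have positive real part. Then
\begin{equation}\label{ep}
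\sum_{n\ge1}\frac{d_{\A/\A^-}(n)d_{\B/\B^-}(n)}n=P\cdot\frac{Y(\A,\B)Y(\A^-,\B^-)}{Y(\A,\B^-)Y(\A^-,\B)}.
\end{equation}
The factor $P$ is holomorphic and bounded when all the shifts have real part greater than $-L/10$. For fixed shifts, $P\to1/\zeta(2)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Comparing Euler products, we find that the local factors of $P$ are $1+O(p^{-8/5})$ in the stated range. When all the shifts are $0$, the value of $P$ comes from $\sum d(n)^2n^{-s}=\zeta(s)^4/\zeta(2s)$.
\end{proof}

For $\Re X\ge1$ and $\Re X\ll1$ we have
\begin{equation}\label{zb}
\zeta(1+X/L)\ll L,\qquad \zeta(1+X/L)^{-1}\ll|X|^2/L.
\end{equation}
In our applications each sum $X$ of two shifts is either of this kind or a fixed non-zero real number. So the right side of \eqref{ep} is at most $L^4$ times a polynomial in the moduli of the shifts. When it is multiplied by $\zeta(2)L^{-4}$ and integrated against the transforms of Section 2, dominated convergence applies. In the limit $\zeta(2)P$ becomes $1$ and each $L^{-1}\zeta(1+X/L)$ becomes $1/X$.

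The last lemma is a variant of Selberg's form \cite{Se1} of Littlewood's lemma, with a weight of polynomial growth.

\begin{lemma}\label{count}
For each $n\ge2$ there is a positive measure $\mathfrak m_n$ on $\overline\Omega$ whose projection to the $y$-axis has density at most
\begin{equation}\label{dens}
\frac{9c}4\Big(n(n-1)y^{n-2}+\frac{9y^n}Q+\frac{45y^{n+2}}{(n+1)(n+2)Q^2}\Big),
\end{equation}
and which has the following property. Let $U$ be holomorphic near $\overline\Omega$, with $U\ll e^{-\delta y}$ on $\overline\Omega$ for some $\delta>0$. Let $\omega=0$ or $\omega=e^{-2y/3}$. Then, counting multiplicities,
\[
4\pi\sum_{U(z)=1}J_n(z)\le\int\big((1-\omega)|U|^2+2\omega\Re U-\omega-\log(1-\omega)\big)d\mathfrak m_n.
\]
\end{lemma}

\begin{proof}
The function $J$ is continuous, positive and harmonic in $\Omega$, and zero elsewhere. So its Laplacian is a positive measure $\mathfrak m$ on $\partial\Omega$. Green's formula gives
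\begin{equation}\label{green}
2\pi\sum_{U(z)=1}J(z)=\int\log|(1-U)e^U|\,d\mathfrak m.
\end{equation}
There is no contribution from infinity, since $J$ and its gradient grow polynomially while $U$ decays exponentially.

We have $\int J\,dx=\frac{9c}4A(y)$, where $A(y)=y(1+y^2/Q)^{3/2}$ for $y\ge0$ and $A(y)=0$ for $y<0$. The projection of $\mathfrak m$ is therefore $\frac{9c}4A''$. This second derivative consists of a unit mass at $0$ and the density
\[
\frac{9y/Q+12y^3/Q^2}{(1+y^2/Q)^{1/2}}\le\frac{9y}Q+\frac{15y^3}{2Q^2}\qquad(y>0).
\]
Since $v+\Omega\subset\Omega$ for $v>0$, we may apply \eqref{green} to $U(z+v)$ and integrate against $n(n-1)v^{n-2}dv$. This gives \eqref{green}, with $J_n$ in place of $J$, for a measure $\mathfrak m_n$ satisfying \eqref{dens}. Finally use $\log X\le(1-\omega)X-1-\log(1-\omega)$ with $X=|1-U|^2$.
\end{proof}

\section{Evaluation of $\M_1$ and $\M_2$}
If $h\ne k$ and $\min(h,k)\le T^{1-\epsilon}$, repeated integration by parts gives
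\begin{equation}\label{off}
\int w(t)(h/k)^{-it}dt\ll T^{-100}.
\end{equation}
Let $f$ be real, smooth and compactly supported in $a,b,\theta>0$; for the moment it need not be symmetric. By \eqref{off}, only the diagonal terms matter in $\langle|R_f|^2\rangle$. Apply \eqref{inv} on lines of real part $1$, and then Lemma \ref{euler} with $\A=\{\xi,\eta'\}$ and $\B=\{\xi',\eta\}$. The factors $\xi+\eta$ and $\xi'+\eta'$ cancel, and in the limit we are left with the integral of $\widetilde f(\xi,\eta)\widetilde f(\xi',\eta')/((\xi+\xi')(\eta+\eta'))$. Hence
\begin{equation}\label{norm}
\langle|R_f|^2\rangle\to\|f\|^2,\qquad\langle|R_f|^2\rangle\ll|f|_N^2
\end{equation}
for an absolute $N$. This evaluates $\M_1$.

Now let $f$ be as in Theorem \ref{t2}, so that $m,n\le T^{1/4-\epsilon}$ in \eqref{Rf}. Then $R(t-iy_\rho/L)\ll T^{1/4}$, and we may replace $w(t)$ by $w(\gamma)$ in $\M_2$ with an error $O(T^{-1/2})$. Write $R(t)^2=\sum_qC(q)q^{-it}$, where $q$ runs over the positive rationals and $C(q)=C(1/q)$. Integrating over $t$ gives
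\[
\M_2=\frac{\zeta(2)}{L^4\int w}\cdot\frac{2c}L\sum_qC(q)\kappa^*([q])\sum_\rho w(\gamma)q^{\rho-1/2}+o(1).
\]
For $q=1$ the inner sum is $(L+O(1))\int w/2\pi$. For $q\ne1$ we use Lemma \ref{gonek}. Its error term contributes $O(L^2)$ to the double sum for each of the $O(T^{1-4\epsilon})$ terms in the expansion of $R^2$. Thus
\begin{equation}\label{M2a}
\M_2=\frac{c\,\zeta(2)}{\pi L^4}\Big(C(1)-\frac2L\sum_{l\ge2}\frac{\Lambda(l)}{\sqrt l}C(l)\kappa^*([l])\Big)+o(1).
\end{equation}

For an integer $l$, the number $\sqrt l\,C(l)$ is the integral of
\[
\sum_{k\ge1}\frac{d_{\{\xi,\xi'\}}(lk)\,d_{\{\eta,\eta'\}}(k)}k
\]
against $(2\pi i)^{-4}\widetilde g(\xi,\eta)\widetilde g(\xi',\eta')$. This sum is $O(d(l)L^4)$, so proper prime powers contribute $o(1)$ to \eqref{M2a}. For $l=p$ we separate the Euler factor at $p$. The sum is then $e^{-\xi[p]}+e^{-\xi'[p]}$ times its value at $l=1$, plus $O(L^4/p)$. By Lemma \ref{euler} and the symmetry of $f$,
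\[
\frac{\zeta(2)}{L^4}\sqrt p\,C(p)=2\iint f(a+[p],b)f(a,b)\,da\,db+O(1/p)+o(1),
\]
uniformly in $p$. Also $C(p)=0$ for $p>T^{1/2}$, and $\zeta(2)L^{-4}C(1)\to\|f\|^2$. Inserting these in \eqref{M2a} and using Mertens' theorem, we obtain \eqref{M2}. This proves Theorem \ref{t2}.

\section{Estimation of $\M_3$}
We first bound the mean square of $V_z$. From it we deduce a weighted density estimate, which we then apply to the derivatives of $R$.

\subsection{The mean square of $V_z$}

\begin{lemma}\label{V}
Let $F$ be real, smooth and supported in a fixed compact subset of $\Delta$ on which $u\ge u_0>0$.

\textup{(i)} For fixed $F$ and fixed $z$ with $y>0$, we have $\langle V_z\overline{R_f}\rangle\to0$ and
\[
\lim_{T\to\infty}\langle|V_z|^2\rangle\le\frac{1-e^{-2y}}{2y}\iiint F^2e^{-2uy}\,da\,db\,du.
\]

\textup{(ii)} There is an absolute $N$ such that, for each $\delta>0$,
\[
\langle|V_z|^2\rangle\ll_\delta|F|_N^2(1+y)^{2N}e^{-2(u_0-\delta)y}
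\]
uniformly in $F$, $z\in\overline\Omega$ and large $T$.
\end{lemma}

\begin{proof}
Fix $y\ne0$, let $|x|\le L^2$, and put $z'=\bar z$. Expand $\langle|\zeta G_z|^2\rangle$ and apply Lemma \ref{young} with $h=mdn'$ and $k=m'd'n$, so that $hk\le T^{1-2\epsilon}$. Since $\sum_{h,k\le T}(h,k)/hk\ll L^3$, the error terms total $O(|F|_1^2(1+|z|)^2T^{-\epsilon/5})$.

In the main terms insert the integral formulae for $g_z$ and $g_{z'}$, using primes for the variables of the latter. For $\Re z,\Re z'>0$ we have
\[
Z_{h,k}(z,z')=\sum_{hl=kl'}l^{-1/2-z/L}\,l'^{-1/2-z'/L}.
\]
The resulting sum over $m,n,d,m',n',d'$ is therefore \eqref{ep} with
\[
\A=\{z,\xi,\eta'\},\quad\A^-=\{\nu\},\quad\B=\{z',\xi',\eta\},\quad\B^-=\{\nu'\}.
\]
On our lines of integration this sixfold sum converges absolutely as long as the two arguments of $Z_{h,k}$ have real parts greater than $-|y|-1$. By analytic continuation, the identity applies to both main terms. By \eqref{zb} and $\widetilde{F_z}(\xi,\eta,\nu)=\widetilde F(\xi,\eta,\nu-z)$, we get
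\begin{equation}\label{left}
\langle|\zeta G_z|^2\rangle\ll_y|F|_N^2(1+|x|)^{2N}\qquad(|x|\le L^2)
\end{equation}
for an absolute $N\ge2$.

(i) Fix $z$ with $y>0$ and let $T\to\infty$. Each main term becomes the integral of a rational function against $(2\pi i)^{-6}\widetilde{F_z}(\xi,\eta,\nu)\widetilde{F_{z'}}(\xi',\eta',\nu')$. By \eqref{K}, the function for the first main term is
\[
\frac{(z-\xi)(z'-\xi')}{(\eta+\eta')(z+z')(z+\xi')(\xi+z')(\xi+\xi')}\cdot
\frac{(\nu+z')(\nu+\xi')(\nu'+z)(\nu'+\xi)}{(\nu+\nu')(\nu-z)(\nu-\xi)(\nu'-z')(\nu'-\xi')}.
\]
By Cauchy's determinant formula for the triples $(z,\xi,-\nu')$ and $(z',\xi',-\nu)$, this equals
\[
\frac1{\eta+\eta'}\det\begin{pmatrix}
(z+z')^{-1}&(z+\xi')^{-1}&-(\nu-z)^{-1}\\
(\xi+z')^{-1}&(\xi+\xi')^{-1}&-(\nu-\xi)^{-1}\\
(\nu'-z')^{-1}&(\nu'-\xi')^{-1}&(\nu+\nu')^{-1}
\end{pmatrix}.
\]
A term of the determinant containing $(\nu-\xi)^{-1}$ or $(\nu'-\xi')^{-1}$ evaluates $F$ at a negative value of $a$, so it contributes nothing. The three remaining terms give
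\begin{equation}\label{first}
\|f\|^2+\frac{\|F_z\|^2}{2y}-\iint\Big|\int F_ze^{-\bar za}da\Big|^2db\,du.
\end{equation}

In the second main term $(z,z')$ is replaced by $(-z',-z)$ in \eqref{ep}, but not in \eqref{K}. The rational function is now
\begin{multline*}
-e^{-2y}\frac{(z+\eta)(z'+\eta')}{(z+z')(\eta+\eta')(\eta-z')(\eta'-z)}\cdot
\frac{(\nu+\xi')(\nu'+\xi)}{(\nu+\nu')(\xi+\xi')(\nu-\xi)(\nu'-\xi')}\\
=-e^{-2y}\Big(\frac1{(z+z')(\eta+\eta')}+\frac1{(\eta-z')(\eta'-z)}\Big)\\
\times\Big(\frac1{(\nu+\nu')(\xi+\xi')}+\frac1{(\nu-\xi)(\nu'-\xi')}\Big).
\end{multline*}
The last fraction again contributes nothing, and we obtain
\begin{equation}\label{second}
-e^{-2y}\Big(\frac{\|F_z\|^2}{2y}+\iint\Big|\int F_ze^{\bar zb}db\Big|^2da\,du\Big).
\end{equation}

To evaluate $\langle\zeta G_z\overline{R_f}\rangle$ we use $\zeta(s)=\sum_{l\le T}l^{-s}+O(T^{-1/2})$ \cite[Theorem 4.11]{Ti}. The error is negligible because $G_zR_f\ll T^{1/2-\epsilon/2}$. By \eqref{off}, only the terms with $lmdn'=m'n$ remain. Lemma \ref{euler} applies with $\A,\A^-$ as before, $\B=\{\xi',\eta\}$ and $\B^-$ empty. It leads to the integral against $(2\pi i)^{-5}\widetilde{F_z}(\xi,\eta,\nu)\widetilde f(\xi',\eta')$ of
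\begin{multline*}
\frac{(z-\xi)(\nu+\xi')}{(\eta+\eta')(\nu-z)(\nu-\xi)(z+\xi')(\xi+\xi')}\\
=\frac1{\eta+\eta'}\Big(\frac1{(\nu-z)(\xi+\xi')}-\frac1{(\nu-\xi)(z+\xi')}\Big).
\end{multline*}
Hence $\langle\zeta G_z\overline{R_f}\rangle\to\|f\|^2$. Together with \eqref{norm}, \eqref{first} and \eqref{second}, this proves (i).

(ii) The part of $G_z$ coming from the first term of \eqref{gz} with $d\le T^{u_0}$ is $R_f(t)\sum_{d\le T^{u_0}}\mu(d)d^{-s}$. For $y\ge0$, the rest of $G_z$ is $O(|F|_1(1+|z|)Te^{-u_0y})$. Comparing with the series for $1/\zeta(s)$, we get
\begin{equation}\label{right}
V_z(t)\ll|F|_1(1+|z|)T^2e^{-u_0y}\qquad(y\ge2L).
\end{equation}
Let $H=\max(2,2/\delta)$, and consider
\[
\Theta(z)=V_z(t)\,\frac{s-1}{s+1}\,\frac{e^{(z/L)^2}}{(z+2)^N}
\]
as a function of $z$ with values in the Hilbert space with norm $\langle|\cdot|^2\rangle^{1/2}$. It is holomorphic and bounded in the strip $-1\le y\le HL$.

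On $y=-1$ its norm is $O(|F|_N)$. This follows from \eqref{norm} and \eqref{left} when $|x|\le L^2$, and from trivial bounds and the Gaussian factor when $|x|>L^2$. On $y=HL$ its norm is $O_\delta(|F|_Ne^{-(u_0-\delta)HL})$, by \eqref{right}. By the three lines theorem its norm is $O_\delta(|F|_Ne^{-(u_0-\delta)y})$ throughout the strip.

For $z\in\overline\Omega$ with $y\le HL$ and $t\asymp T$, we have $|e^{(z/L)^2}(s-1)/(s+1)|\gg_\delta1$, so (ii) follows in this range. For $y>HL$ it follows directly from \eqref{right}.
\end{proof}

\subsection{A weighted density estimate}

\begin{lemma}\label{dense}
Let $c\ge3\pi/2$ and let $f\in C_c^\infty(D)$ be real, but not necessarily symmetric. Then
\[
\limsup_{T\to\infty}\Big\langle|R_f|^2\sum_\rho J_n(z_\rho)\Big\rangle\le
\begin{cases}
\iint f^2W(\theta)\,da\,db,&n=2,\\[3pt]
2^{-n}n!\iint f^2\theta^{1-n}\Psi(\theta)\,da\,db,&n\ge4.
\end{cases}
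\]
\end{lemma}

\begin{proof}
Take any real $F\in C_c^\infty(\Delta)$ with $\int F\,du=f$. For $t\in[T/2,T]$ with $R_f(t)\ne0$, put $U(z)=V_z(t)/R_f(t)$. The pole of $\zeta$ lies outside $\overline\Omega$, and $U$ decays exponentially by \eqref{right}. Moreover $1-U=\zeta G_z/R_f$ vanishes at every $z_\rho$, to at least the multiplicity of $\rho$. Since $J_n\ge0$, Lemma \ref{count} gives
\begin{multline}\label{key}
4\pi\Big\langle|R_f|^2\sum_\rho J_n(z_\rho)\Big\rangle\le\int\Big((1-\omega)\langle|V_z|^2\rangle+2\omega\Re\langle V_z\overline{R_f}\rangle\\
-\big(\omega+\log(1-\omega)\big)\langle|R_f|^2\rangle\Big)d\mathfrak m_n.
\end{multline}

Choose $F=f(a,b)\theta^{-1}\phi(u/\theta)$, where $\phi\in C_c^\infty(0,1)$ and $\int\phi=1$. By Lemma \ref{V}(ii) we may let $T\to\infty$ under the integral sign. We then apply Lemma \ref{V}(i) and \eqref{dens}. Finally we let $\phi(v)$ tend to $(n+1)v^n$, keeping $0\le\phi(v)\le2(n+1)v^n$. In this limit
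\begin{equation}\label{mom}
\int F^2u^{-k}du\to\frac{(n+1)^2f^2}{(2n+1-k)\theta^{k+1}}\qquad(0\le k\le n+2).
\end{equation}

For $n\ge4$ take $\omega=0$ and discard the factor $1-e^{-2y}$. We have $\int_0^\infty y^{k-1}e^{-2uy}dy=(k-1)!(2u)^{-k}$. So the upper limit in the lemma is at most the integral of $f^2$ against
\[
\frac{9c}{8\pi}\,\frac{n!\,(n+1)^2}{2^n\theta^{n-1}}\Big(\frac1{(n-2)(n+3)}+\frac9{4n(n+1)Q\theta^2}+\frac{45}{16(n+2)(n-1)Q^2\theta^4}\Big).
\]
After multiplication by $(n+1)^2$, each of the three terms in parentheses decreases with $n$. At $n=4$ their sum is
\[
\frac{25}{14}+\frac{45}{16Q\theta^2}+\frac{125}{32Q^2\theta^4}.
\]
Since $Q\ge149.89$, this gives the bound for $n\ge4$.

For $n=2$ take $\omega=e^{-2y/3}$ and put $X=2y$. The upper limit is at most the integral over $a,b$ of
\begin{multline*}
\frac{9c}{16\pi}\int_0^\infty\Big(1+\frac{9X^2}{8Q}+\frac{15X^4}{128Q^2}\Big)\\
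\times\Big(f^2\sum_{k\ge2}\frac{e^{-kX/3}}k+\frac{(1-e^{-X/3})(1-e^{-X})}X\int F^2e^{-uX}du\Big)dX.
\end{multline*}
In the $X$-integral the coefficient of $f^2$ is
\[
3(\zeta(2)-1)+\frac{243}{4Q}(\zeta(4)-1)+\frac{10935}{16Q^2}(\zeta(6)-1)<1.97.
\]
For $0<u\le\frac12$ we have
\begin{align*}
\int_0^\infty\frac{(1-e^{-X/3})(1-e^{-X})}Xe^{-uX}dX&=\log\Big(1+\frac1{u(3u+4)}\Big)\\
&\le\log2+\frac12\Big(\frac1{4u}-\frac3{22}-1\Big)<\frac18+\frac1{8u}.
\end{align*}
In the terms with $X^2$ and $X^4$ we bound $(1-e^{-X/3})(1-e^{-X})$ by $1$. The coefficient of $F^2\,du$ is therefore at most
\[
\frac18+\frac1{8u}+\frac9{8Qu^2}+\frac{45}{64Q^2u^4}.
\]
By \eqref{mom} this contributes
\[
f^2\Big(\frac9{40\theta}+\frac9{32\theta^2}+\frac{27}{8Q\theta^3}+\frac{405}{64Q^2\theta^5}\Big),
\]
and the bound for $n=2$ follows.
\end{proof}

\subsection{Completion of the proof}
Let $f$ be as in Theorem \ref{t3}, and put $R_j=L^{-j}R^{(j)}(t)$. These functions are real. Since $(\partial_a+\partial_b)(a-b)=0$, we have $R_j=(-i)^jR_{(a-b)^jf}$. Write
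\[
\Sigma(j,n)=\frac1{j!^2}\Big\langle R_j^2\sum_\rho J_n(z_\rho)\Big\rangle.
\]
By Taylor's formula,
\[
R(t+iy/L)-R(t)=E_0+i(yR_1+E_1),
\]
where $E_0$ and $E_1$ are sums of $\pm y^jR_j/j!$ over even $j\ge2$ and odd $j\ge3$ respectively. Also
\[
(yR_1+E_1)^2\le\Big(1+\frac{y^2}{12c^2}\Big)y^2R_1^2+\Big(1+\frac{12c^2}{y^2}\Big)E_1^2.
\]
So \eqref{Jlow} and Minkowski's inequality give
\begin{equation}\label{mink}
\begin{split}
\M_3\le\Sigma(1,2)&+\Big(\sum_{j\ge2\text{ even}}\Sigma(j,2j)^{1/2}\Big)^2\\
&+\Big(\sum_{j\ge3\text{ odd}}\big(\Sigma(j,2j)+12c^2\Sigma(j,2j-2)\big)^{1/2}\Big)^2.
\end{split}
\end{equation}

We check that these series converge uniformly in $T$. Split $f$ into finitely many smooth pieces $f_l$, with $\theta_l\le\theta\le1.05\theta_l$ on the support of $f_l$. There $|a-b|\le0.7\theta_l$. Fix $\phi_l\in C_c^\infty(0.9\theta_l,\theta_l)$ with integral $1$. Apply \eqref{key} with $\omega=0$ to
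\[
F=(a-b)^jf_l(a,b)\phi_l(u),\qquad\text{for which}\quad|F|_N\ll j^N(0.7\theta_l)^j.
\]
Use \eqref{dens}, and Lemma \ref{V}(ii) with $u_0=0.9\theta_l$ and $\delta=0.1\theta_l$. For $n=2j$ or $n=2j-2$ we obtain, uniformly in large $T$,
\[
\Sigma(j,n)\ll\frac{j^{2N+2}}{j!^2}\sum_l(0.7\theta_l)^{2j}\int_0^\infty y^{n-2}(1+y)^{2N+4}e^{-1.6\theta_ly}dy\ll j^{O(1)}\Big(\frac78\Big)^{2j}.
\]

We may therefore take upper limits term by term in \eqref{mink}. Lemma \ref{dense}, applied to $(a-b)^jf=(\tau\theta)^jf$, gives
\[
\limsup_{T\to\infty}\M_3\le S_1+\Big(\sum_{j\ge2\text{ even}}\sqrt{S_j}\Big)^2+\Big(\sum_{j\ge3\text{ odd}}\sqrt{S_j}\Big)^2.
\]
Since $|\tau|\le\frac23$ on $D$ and $e_j$ is decreasing, $\sqrt{S_{j+2}}\le\frac49\sqrt{S_j}$ for $j\ge2$. Summing the geometric series from $j=4$ and from $j=5$ yields \eqref{M3}. This proves Theorem \ref{t3}.

\end{document}
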